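\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\parskip=\medskipamount
\newtheorem{definition}{Definition}[section]
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{corollary}[definition]{Corollary}
\newtheorem{remark}[definition]{\it Remark}
\numberwithin{equation}{section}
\def\R{\mathbb{R}}
\def\cD{\mathcal{D}}
\def\cT{\mathcal{T}}

\begin{document}
\title{Homotopy classification of Nambu-Poisson structures with null modular class}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove a parametric and relative $h$-principle, on closed manifolds, for regular Nambu-Poisson structures with null modular class or, equivalently, for foliations with an invariant transverse volume. It holds for every order $n\geq 3$ and every codimension $q\geq 8$. In particular, two such structures can be deformed one into the other, keeping an invariant volume, if and only if their formal data are homotopic. Some applications are given.
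\end{abstract}

\section{Introduction}

The mechanics of Nambu \cite{N} was built around the Liouville theorem. However, on a Nambu-Poisson manifold in the sense of Takhtajan \cite{Ta} there may be no volume form which is preserved by all the Hamiltonian vector fields. The obstruction is the modular class. Ib\'a\~nez, de Le\'on, L\'opez, Marrero and Padr\'on \cite{ILLMP} showed that the modular class of a regular structure is null precisely when the characteristic foliation has a basic volume, and that in this case the Nambu-Poisson cohomology is dual to the canonical homology. They obtained examples from products, and structures with non null modular class from the Godbillon-Vey invariant. This leaves a global problem: to describe, up to deformation, all the regular structures with null modular class on a given closed manifold.

The purpose of this paper is to reduce that problem to homotopy theory. On an oriented manifold $M$ of dimension $n+q$, a regular structure of order $n\geq 3$ with an invariant volume amounts to a $q$-form $\mu$ which is closed, decomposable and nowhere zero. Such a form has two formal invariants: a volume preserving Haefliger cocycle, and an epimorphism from $TM$ onto the normal bundle of the cocycle. We prove that there are no others.

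{\it If $M$ is closed, $n\geq 3$ and $q\geq 8$, then every compact family of formal structures is homotopic to a family of genuine ones, and the homotopy is constant near any closed set around which the family was already genuine.}

\noindent Thus the genuine and the formal structures have the same deformation classes, and the same is true for families with any number of parameters.

For open manifolds, results of this kind go back to Haefliger \cite{Ha1,Ha2}. For closed manifolds and foliations without transverse structure, the existence theorem is due to Thurston \cite{Th} (see also \cite{Me,MV}), and families were treated by Eliashberg and Mishachev \cite{EM2} by means of their wrinkling theorem \cite{EM1}. These proofs fill certain holes with foliations of Reeb type, whose holonomy does not preserve a volume. When the leaves are curves, the volume preserving $h$-principle is a theorem of Gromov \cite{Gr}. The classifying space of volume preserving cocycles was studied by McDuff \cite{Mc}. We know of no published classification theorem for volume preserving foliations of closed manifolds with leaves of higher dimension and codimension greater than one. Our proof uses the wrinkling theorem and Gromov's convex integration, and it follows \cite{EM2} in treating one wrinkle at a time. It does not use the perfectness of any diffeomorphism group.

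The definitions and the quoted theorems are collected in Section 2. In Section 3 we consider open sets which are fibered by closed hypersurfaces of the leaves. There the structure reduces to a divergence free flow, which is flexible. We also introduce the twisted structures of order 3. These contain a path of tori, tangent to the foliation, along which the longitude of an unknotted torus turns into its meridian. In Section 4 we send a flow along such a path in order to perform a Dehn surgery on the leaves without changing the ambient manifold. In Section 5 this surgery is used to eliminate a wrinkle of any order $n\geq 3$.

To classify structures it is not enough to know that twisted structures exist, since they have to be produced by a deformation of a given structure. This is done in Section 6. We tilt the leaves until they are tangent to the fibers of a torus bundle, where the integrability condition becomes empty. Finally, in Section 7, we prove the main theorem and deduce some consequences.

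The theorem is false for $q=1$ and for $n=2$. The bound $q\geq 8$ does not depend on $n$ and comes only from Section 6. We do not decide the cases $2\leq q\leq 7$, nor do we compute the homotopy classes of volume preserving cocycles.

\section{Preliminaries}

Everything in this paper is of class $C^\infty$.

\subsection{Nambu-Poisson structures and basic volumes}

Let $M$ be an oriented manifold of dimension $n+q$. For $n\geq 3$, a {\it regular Nambu-Poisson structure of order $n$} is an $n$-vector $\Lambda$ which can be written around each point as $\partial/\partial x^1\wedge\dots\wedge\partial/\partial x^n$. A volume form $\nu$ is {\it invariant} if it is preserved by the Hamiltonian vector fields $i(df_1\wedge\dots\wedge df_{n-1})\Lambda$. This happens if and only if $i(\Lambda)\nu$ is closed, and the modular class is null if and only if there is an invariant volume (see Section 6.1 of \cite{ILLMP}).

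\begin{definition}
A basic volume of order $n$ on a manifold of dimension $n+q$ is a closed $q$-form $\mu$ which is decomposable and nonzero at every point. A deformation is a smooth path of basic volumes.
\end{definition}

The kernel of $\mu$ is a foliation of dimension $n$. Each point lies in a {\it flow box} $\R^n\times O$, with $O\subseteq\R^q$, on which $\mu=dv=dv_1\wedge\dots\wedge dv_q$. The formula $\mu=i(\Lambda)\nu$ identifies the pairs $(\Lambda,\nu)$ with $\nu$ invariant and the pairs $(\mu,\nu)$ with $\nu$ arbitrary. The positive volume forms, and also the positive invariant volumes of a fixed $\Lambda$, are convex sets. Therefore, to classify the regular Nambu-Poisson structures with null modular class, up to deformations which carry an invariant volume along, is the same as to classify the basic volumes up to deformation.

\subsection{Formal structures}

Let $P$ be a manifold of parameters and $X\to P$ a submersion with fibers of dimension $n+q$. Unless otherwise stated, tangent vectors, forms and differentials are taken along the fibers and maps commute with the projections to $P$. For instance, a basic volume on $M\times P$ is a family $\mu_s$, $s\in P$, of basic volumes on $M$.

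Denote by $\Gamma_P$ the groupoid of germs of diffeomorphisms $(v,s)\mapsto(g_s(v),s)$ of $\R^q\times P$ such that each $g_s$ preserves $dv$, with the sheaf topology. A {\it volume cocycle} $\gamma$ on $X$ is given, up to the usual equivalence, by an open cover $\{U_i\}$, smooth maps $f_i:U_i\to\R^q\times P$ and continuous maps $\gamma_{ij}:U_i\cap U_j\to\Gamma_P$ such that
\[
\gamma_{ij}\gamma_{jk}=\gamma_{ik},\qquad f_i=\gamma_{ij}(x)\circ f_j\ \mbox{ near } x.
\]
It determines a normal bundle $N(\gamma)$ of rank $q$ with a volume element ${\rm vol}$, a morphism $d\gamma:TX\to N(\gamma)$ and a closed form $\mu_\gamma=(d\gamma)^*{\rm vol}$. Volume cocycles can be pulled back by arbitrary smooth maps.

\begin{definition}
A formal structure on $X$ is a pair $(\gamma,F)$, where $\gamma$ is a volume cocycle and $F:TX\to N(\gamma)$ is an epimorphism. It is holonomic on an open set if $F=d\gamma$ on that set. A homotopy is a formal structure on $X\times[0,1]\to P\times[0,1]$.
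\end{definition}

Two submersions to $\R^q$ which induce the same $q$-form differ, near each point, by a unique volume preserving germ. Thus a holonomic structure is just a basic volume. Moreover, formal structures can be glued along open sets on which they are holonomic and have the same form $\mu_\gamma$. Note also that a homotopy of formal structures gives a homotopy of the nowhere zero decomposable forms $F^*{\rm vol}$.

Consider an open first order differential relation on the sections of a vector bundle. A {\it principal subspace} is the affine space of the 1-jets with a given value and a given derivative along a hyperplane. The relation is {\it ample} if each component of its intersection with each principal subspace has the whole subspace as convex hull.

\begin{theorem}\label{gromov}{\rm\cite{Gr,EM3}}
A formal solution of an open ample relation which is genuine near a closed set $K$ is homotopic to a genuine solution, relative to a neighborhood of $K$. The same is true for paths of formal solutions with genuine end points, relative to the end points.
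\end{theorem}

\subsection{Wrinkles}

Let $p=\dim P$, $y=(s,y')\in\R^p\times\R^{q-1}$, $z\in\R$ and $x\in\R^n$. For a nondegenerate quadratic form $Q$ on $\R^n$ we put
\[
u(y,z)=z^3+3(|y|^2-1)z,\qquad w(y,z,x)=(y,u(y,z)+Q(x)).
\]
The last coordinate of the target will be denoted by $\tau$. The singular points of $w$ form the boundary of the disc
\[
D=\{x=0,\ |y|^2+z^2\leq 1\}=\{x=0,\ u_z\leq 0\}.
\]
Let $U$ be an open neighborhood of $D$. A {\it regularization} of $dw$ on $U$ is obtained by replacing the entry $u_z$ of the Jacobian matrix by a function which is positive on $\{x=0\}$ and equal to $u_z$ outside a compact subset of $U$. The regularizations are epimorphisms and they form a convex set. Hence we may always suppose that a regularization differs from $dw$ only in as small a neighborhood of $D$ as we wish.

A formal structure $(\gamma,F)$ has a {\it wrinkle} on an open set if, in suitable coordinates compatible with the projection to $P$, this set is such a neighborhood $U$, the cocycle $\gamma$ is the pullback by $w$ of the cocycle of a volume form $\Omega$ defined near $w(U)$, and $F$ is a regularization of $dw$.

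\begin{theorem}\label{wrinkling}{\rm\cite{EM1,EM2}}
Suppose that a formal structure on $M\times P$ is holonomic near a closed set $K$ which contains the boundary and has relatively compact complement. Then it is homotopic, relative to a neighborhood of $K$, to one which is holonomic except for finitely many disjoint and arbitrarily small wrinkles. The classes $[\mu_{\gamma_s}]\in H^q(M,\R)$ are constant during the homotopy.
\end{theorem}

For a cocycle with one chart this is the fibered wrinkling theorem of \cite{EM1}, which changes the chart by an arbitrarily $C^0$-small amount. The general case follows one chart at a time. Indeed, a cocycle is induced from a foliation by a section of its graph \cite{Ha2}. So a $C^0$-small change of a chart with compact support defines a change of the cocycle, and it alters $\mu_\gamma$ by an exact form. At each step one keeps the wrinkles which meet a given compact part of the chart, cuts off the homotopy away from these wrinkles and this part, and leaves them untouched afterwards.

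\section{Tubes and twisted structures}

In dimension $q+1$ every $q$-form is decomposable. We will need the following version of Gromov's theorem on divergence free vector fields.

\begin{lemma}\label{flow}
Let $\mu$ be a basic volume of order $1$ on $W\to P$, with $q\geq 2$, and let $K\subseteq W$ be closed. Let $\alpha$ be a $(q-1)$-form with compact support. Suppose that $\omega_\sigma$, $0\leq\sigma\leq 1$, are nowhere zero $q$-forms, equal to $\mu$ outside a compact set, with $\omega_0=\mu$ and with $\omega_1=\mu+d\alpha$ near $K$. Then there is a deformation $\mu_t$ of $\mu$, with compact support, such that $\mu_1=\mu+d\alpha$ near $K$.

Moreover, there are nowhere zero forms $\omega_{t,\sigma}$, equal to $\mu$ outside a compact set, such that
\[
\omega_{t,0}=\mu_t,\qquad\omega_{0,\sigma}=\omega_\sigma,\qquad\omega_{1,\sigma}=\mu_1,\qquad\omega_{t,1}=\omega_1\mbox{ near }K.
\]
\end{lemma}
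{\it Proof:} Consider on the total space $W$ the open relation $\mu+d\beta\neq 0$. On the principal subspace associated with a covector $\xi$, the form $d\beta$ varies by the terms $\xi\wedge a$. These terms vanish if $\xi$ is zero on the fiber, and otherwise they fill a space of dimension $q$. Thus the complement of the relation in a principal subspace is empty, is everything, or is an affine subspace of codimension $q\geq 2$. Hence the relation is ample.

Up to a contractible choice, a formal solution is a $(q-1)$-form together with a nowhere zero $q$-form. By Theorem \ref{gromov}, the formal solution $(\alpha,\omega_1)$ can be joined to a genuine solution $\alpha_1$ by a path $(\alpha'_t,\omega'_t)$ which is constant near $K$ and outside a compact set. Now apply the second part of that theorem to the path $(\sigma\alpha,\omega_\sigma)$ followed by $(\alpha'_t,\omega'_t)$. We obtain a path $\mu_t=\mu+d\alpha_t$ which is homotopic, with fixed end points, to $\omega_\sigma$ followed by $\omega'_t$. After a reparametrization, this homotopy is the required square. \hfill$\Box$

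It is enough that $\alpha$ and $\omega_\sigma$ be given near $K$, since we can multiply $\alpha$ and $\sigma$ by a cut-off function.

A {\it tube} for a basic volume $\mu$ is an open set $E$ with a locally trivial fibration $\pi:E\to W$ whose fibers are closed connected hypersurfaces of the leaves. Then $\mu=\pi^*\mu_W$, for a basic volume $\mu_W$ of order 1. Every deformation of $\mu_W$ with compact support lifts to a deformation of $\mu$ with compact support in $E$.

Next, we suppose that $n=3$. In $\R^3=\R^2\times\R$, with coordinates $(\xi,\zeta)$, we consider the solid torus and the ball
\[
\cT=\{1<|\xi|<3,\ |\zeta|<2\},\qquad\cD=\{|\xi|<3,\ 1<\zeta<2\}.
\]
For $r\in J=(\frac{1}{10},\frac{4}{10})$, let $H_r\subset\cT\cap\cD$ be the torus of the points at distance $r$ from the circle $\{|\xi|=2,\ \zeta=\frac32\}$. Its {\it longitudes} are the orbits of the rotations of $\R^2$, and its {\it meridians} are its sections by the half-planes bounded by the axis. We use these circles to identify $H_r$ with $T^2$, and we put
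\[
\varphi:T^2\to T^2,\qquad\varphi(\theta_1,\theta_2)=(\theta_2,-\theta_1).
\]

Let $X$ be an oriented manifold with a basic volume of order 3. A {\it path of tori} is a smooth family of embeddings $j_t:T^2\to X$, each of which has its image in a leaf and has trivial holonomy. A {\it standard torus} is the restriction to $H_{1/4}$ of an embedding of $\overline{\cD}$ in a leaf.

\begin{definition}
The basic volume is twisted if there is a path of tori such that $j_0$ is standard and $j_1=j_0\circ\varphi$.
\end{definition}

If $X$ is connected, any two balls embedded in leaves are isotopic through such balls, up to a reflection. A reflection in a plane of symmetry of $H_{1/4}$ replaces $\varphi$ by $\varphi^{-1}$, and so does the reversal of the path. Therefore, in a connected twisted manifold, any standard torus can be taken as $j_0$.

\begin{lemma}\label{handle}
Let $q\geq 3$ and let $\cD\times O\subseteq X$ be a flow box, where $O$ is a ball centered at $0$. Let $X_+$ be a connected twisted open subset of $X$ which meets this box in $\{v_1>0\}$. Then there is a tube $T^2\times(-\epsilon,1+\epsilon)\times\R^q\subset X$ such that:
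\begin{enumerate}
\item[$(i)$] Its part over $(0,1)$ lies in $X_+$.
\item[$(ii)$] The remaining fibers are tori $H_r\times\{v\}$, with $v_1\leq 0$ and $r$ near $\frac14$.
\item[$(iii)$] The transport from one end to the other preserves the orientation of these tori and takes a longitude to a meridian.
\end{enumerate}
The tube can be chosen disjoint from finitely many given paths of tori and compact pieces of leaves.
\end{lemma}
{\it Proof:} Take a path of tori $j_t$ which leaves $\{v_1=0\}$ by translating $H_{1/4}$ in the direction $v_1$, follows a twisting path in $X_+$, and returns in the same way to a different point of $\{v_1=0\}$. Since the holonomy is trivial and the leaves are oriented, $j_t$ extends to a smooth family of embeddings $\hat\jmath_t:T^2\times\R\times\R^q\to X$ which send each $T^2\times\R\times\{v\}$ into a leaf. Near the ends we choose them so that the tori $T^2\times\{\mbox{point}\}$ go to tori $H_r\times\{v\}$.

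Replace $j_t$ by $\hat\jmath_t(\,\cdot\,,0,c(t))$, where $c$ is a small path in $\R^q$ which vanishes near the ends. The transverse velocity of this path of tori does not depend on the point of $T^2$. It has the form $c'(t)+Y_t(c(t))$, and so it is nowhere zero for a generic $c$. If the tori with parameters $(t,v)$ and $(t',v')$ meet, then $v'=g(t,t',v)$, where $g$ belongs to a countable set of local changes of transverse coordinates. These conditions have codimension $q>2$. Thus, for a generic $c$, the tori are pairwise disjoint. For the same reason they miss the given paths and pieces of leaves, if the two end points are also generic.

Finally, restrict $\hat\jmath_t$ to $T^2\times\R\times\Pi_t$, where $\Pi_t$ is a hyperplane through $c(t)$ transverse to the velocity. The resulting map is a local diffeomorphism along the path of tori and it is injective on this path. A thin neighborhood, slightly prolonged at both ends, is the required tube. \hfill$\Box$

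We will call such a tube a {\it handle}. The following property will be proved in Section 6 for $q\geq 8$.

\noindent $(T_q)$ {\it The basic volume $dv$ of $\R^3\times\R^q$ has a deformation, with compact support, to a twisted one.}

Using a linear contraction and multiplying the forms by a constant, such a deformation can be placed in any flow box.

\section{A surgery on the leaves}

Let $P_0$ be an open ball in $\R^p$ and let $B\to P_0$ be a submersion with $q$-dimensional fibers and a volume form $\Omega$. Suppose that we are given an open subset $B^-\subset B$, which is a trivial bundle over $P_0$ with fiber $\R^q$, a section $b_0$ of $B$ and an open neighborhood $B_0$ of this section. Suppose also that near $b_0$ there are coordinates $v$ on the fibers such that
\[
b_0=\{v=0\},\qquad B^-=\{v_1<0\},\qquad\Omega=dv.
\]
We regard $\Omega$ as a basic volume of order 3 on
\begin{equation}\label{X}
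X=(\cT\times B)\cup(\cD\times B_0)\subset\R^3\times B.
\end{equation}
Let $V=\{|\xi|>1\}\cup\{\infty\}$, an open disc in $S^2$, and let $V_0=\{1<|\xi|<\frac{11}{10}\}$. The next result says that, after a deformation, the longitudes bound discs in the leaves.

\begin{proposition}\label{surgery}
Assume that $q\geq 3$ and that $(T_q)$ holds. For every compact set $B'\subset B^-$ there exist a deformation $\mu_t$ of $\Omega$ with compact support in $X$, an open neighborhood $B''$ of $B'$ in $B^-$ and an open embedding
\[
\Theta:V\times(-1,1)\times B''\longrightarrow X
\]
such that $\Theta^*\mu_1=\Omega$ and $\Theta$ is the inclusion on $V_0\times(-1,1)\times B''$.
\end{proposition}
{\it Proof:} Enlarging $B'$, we may suppose that it is the product of two closed balls in $B^-\cong\R^q\times P_0$, and then it suffices to take its interior as $B''$. Let $P_1$ be a relatively compact open ball in $P_0$ which contains the projection of $B'$. Choose a ball $O$ around $v=0$ which lies in $B_0$ for all the parameters near $\overline{P_1}$.

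First, we perform the deformation $(T_q)$ in $X_+=\cD\times(O\cap\{v_1>0\})$, multiplying the time by a cut-off function of $s$ which is 1 on $P_1$. From now on we work over $P_1$. Lemma \ref{handle} gives a handle which does not depend on $s$. Its union with the tori $H_r\times\{b\}$, $r\in J$, $b\in B^-$, is a tube $E\to W$. Here $W$ is obtained by adding an orientable 1-handle to each fiber of $J\times B^-$.

Next, we construct an embedding $e$ of a neighborhood of $J\times B'$ in $W$ which is the inclusion near both ends of $J$ and passes once over the 1-handle. Divide $J$ into three intervals, so that the feet of the handle lie over the middle one $J_2$. Fix a small closed ball $O'\subset O\cap\{v_1<0\}$. Over the first interval, $e$ is the trace of an isotopy which shrinks the fibers of $B'$ into $O'$ inside $B^-$. Over the third one it is the trace of the reverse isotopy. Over $J_2$ we compose with a fixed embedding of $J_2\times O'$, which is the inclusion near its ends and runs once over the 1-handle.

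Near the closed set $K=e(J\times B')$ we have the basic volume $e_*\Omega$, which agrees with $\mu_W$ near the ends of $J$. Since $H^{q-1}(\R^q)=0$, the Poincar\'e lemma with parameters gives $e_*\Omega-\mu_W=d\alpha$, with $\alpha=0$ near the ends. Since $S^q$ is simply connected and $B'$ is contractible, the two forms are homotopic as nowhere zero forms, relative to the ends. By Lemma \ref{flow} we can deform $\mu_W$, with compact support, so that it becomes $e_*\Omega$ near $K$. We lift this deformation to $E$, and we denote by $\mu_1$ the resulting basic volume.

The torus bundle $e^*E$ over $J\times B'$ has a trivialization which is the given one at the outer end of $J$. At the inner end it differs from the given one by a family of diffeomorphisms of $T^2$. As $B'$ is contractible, we can make this family constant, equal to a linear map which sends longitudes to meridians. Let $L$ be the 3-manifold obtained from $\cT$ by removing the solid torus bounded by $H_{1/4}$ and gluing it back by this map. The trivialization, together with the inclusion on the two components of $\cT-\bigcup_{r\in J}H_r$, defines an open embedding $L\times B''\to X$ which pulls $\mu_1$ back to $\Omega$.

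Finally, extend $V_0\times\{0\}$ to an annulus of revolution in $\cT$ which ends on a longitude of $H_{1/4}$. In $L$ this longitude bounds a disc of the new solid torus. We get a two-sided embedding of $V$ in $L$. It has a tubular neighborhood $V\times(-1,1)\to L$ which is the inclusion on $V_0\times(-1,1)$, and this gives $\Theta$. \hfill$\Box$

\begin{remark}\label{external}{\rm
Property $(T_q)$ was used only to find the handle. Suppose that $p=0$, that $X$ is open in a larger manifold with a basic volume, and that this manifold contains a handle whose part over $[0,1]$ misses $\cT\times B^-$. Then the conclusion holds without $(T_q)$. The support of the deformation and the image of $\Theta$ lie in the union of $\cT\times B^-$ with the handle.}
\end{remark}

\section{Elimination of a wrinkle}

In this section we consider a wrinkle $(U,w,\Omega)$, with $n\geq 3$ and $q\geq 3$, and we write $\mu=w^*\Omega$. We orient the fibers of $\{x=0\}$ so that $\mu$ is positive where $u_z>0$. The flux of $\mu$ through $D$ is negative. We begin by compensating it. For a small $\varepsilon>0$, put
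\[
C=D\cup\{x=0,\ |s|\leq 1,\ 1\leq|y|\leq 1+\varepsilon,\ |u(y,z)|\leq\varepsilon\}\subset U.
\]
The fibers $C_s$, $|s|\leq 1$, are compact and connected.

\begin{lemma}\label{flux}
After passing to another system of wrinkle coordinates, defined near $C$ and equal to the given one near $D$, we have $\int_{C_s}\mu>0$ for all $|s|\leq 1$.
\end{lemma}
{\it Proof:} For $|y|>1$, the functions $(y,\tau,x)$, with $\tau=u+Q$, are coordinates. If $\varepsilon$ is small, $U$ contains all the points with $1\leq|y|\leq 1+2\varepsilon$, $|\tau|\leq\varepsilon$ and $|x|\leq\varepsilon$.

For $|s|\leq 1$, consider the ball $\{|y|\leq 1+\varepsilon\}$ of $\R^{q-1}$ and its boundary point on the positive $y'_1$-axis. We identify a neighborhood of this point, smoothly in $s$, with a fixed half-space model. In this model we push out a finger which winds many times around a small circle in $\{1+\varepsilon<|y|<1+2\varepsilon\}$. This is possible because $q-1\geq 2$. We obtain an immersion $\psi$ which preserves $s$, is the identity on $\{|y|\leq 1+\varepsilon/2\}$ and has arbitrarily large volume on each fiber. Let $c(y)\in\R^n$ be a small multiple of a fixed vector, with a coefficient which is zero off the finger and strictly increasing along it. Then $(\psi,c)$ is injective.

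The map
\[
\Psi(y,\tau,x)=(\psi(y),\tau,x+c(y)),
\]
extended by the identity, is a local diffeomorphism which is injective on $C$. Hence it embeds a neighborhood of $C$ in $U$. Since $w\circ\Psi=(\psi\times{\rm id})\circ w$, it defines new wrinkle coordinates, with volume form $(\psi\times{\rm id})^*\Omega$. The flux through $D_s$ has not changed, while the flux through the rest of $C_s$ is as large as we wish. \hfill$\Box$

The second step is to close up the level sets of $Q$.

\begin{lemma}\label{closing}
Assume $(T_q)$. After a deformation with compact support in $U-\{x=0\}$, there exist an open neighborhood $A$ of $C$ in $\{x=0\}$, an $n$-manifold $S$ containing a neighborhood of $0\in\R^n$, a proper function $\widetilde Q:S\to(-\delta,\delta)$ and an open embedding $\iota:A\times S\to U$ such that:
\begin{enumerate}
\item[$(i)$] Near $0$, $\widetilde Q=Q$ and $\iota$ is the inclusion. Moreover, $\widetilde Q$ has no other critical point.
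\item[$(ii)$] $\iota^*\gamma$ is the pullback by ${\rm id}\times\widetilde Q$ of the cocycle of the basic volume
\[
\mu_W=(y,u(y,z)+a)^*\Omega\quad\mbox{on}\quad W=A\times(-\delta,\delta),
\]
where $a$ is the coordinate of $(-\delta,\delta)$.
\end{enumerate}
\end{lemma}
{\it Proof:} We distinguish two cases.

If $Q$ is definite, we take $S=\{|Q|<\delta\}$ with $A$ and $\delta$ small. No deformation is needed.

Suppose that $Q$ is indefinite. Since $n\geq 3$, after changing the signs of $z$ and $\tau$ if necessary, we have
\[
Q=|x'|^2-|x''|^2,\qquad x'\in\R^k,\quad x''\in\R^l,\quad k\geq 2,\quad l\geq 1.
\]
On $\{x''\neq 0\}$ we use the coordinates $(x',z,x''/|x''|,y,\tau)$. They are subject to the condition
\begin{equation}\label{domain}
|x''|^2=|x'|^2+u(y,z)-\tau>0,
\end{equation}
and in these coordinates $\mu=\Omega$. Fix a neighborhood $A_0$ of $C$ in $\{x=0\}$ and $\rho>0$ such that $\overline{A_0}\times\{|x|\leq 10\rho\}$ is a compact subset of $U$.

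The map $w$ is injective on $C$. Indeed, $u(y,\cdot)$ is strictly decreasing on $D$ for $|y|<1$ and strictly increasing for $|y|\geq 1$. Thus $z$ is a continuous function on $w(C)$. Given $\kappa>0$, choose a smooth function $z_0(y,\tau)$ which differs from it by less than $\kappa/2$ on $w(C)$, and put
\[
\zeta=(z-z_0(y,\tau))/\kappa.
\]
If $\kappa$ is small and $B$ is a small open neighborhood of $w(C)$, then
\begin{equation}\label{small}
(y,z)\in A_0\quad\mbox{and}\quad|u(y,z)-\tau|<\rho^2,\qquad\mbox{for }(y,\tau)\in B,\ |\zeta|\leq 2.
\end{equation}
The set $w(C)$ is a union of symmetric intervals in the direction $\tau$, over $\{|s|\leq 1,\ |y|\leq 1+\varepsilon\}$. Hence, for a small $\eta>0$, $R=1+\varepsilon+\eta$ and a suitable smooth positive function $h$, the set
\[
B^-=\{|s|<1+\eta,\ |y|<R,\ |\tau|<h(y)\}
\]
contains $w(C)$ and has its closure in $B$. Let $b_0(s)$ be the point with $\tau=0$, $|y|=R$ and $y'$ on the positive $y'_1$-axis. At the points of $w(C)$ with $|y|=1+\varepsilon$ and $\tau=0$, the inequality $\zeta\geq 1$ implies that $z>\kappa/2$. Therefore, if $\eta$ is small, there is a neighborhood $B_0$ of $b_0$ such that
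\begin{equation}\label{positive}
u(y,z)-\tau>0,\qquad\mbox{for }(y,\tau)\in B_0,\ 1\leq\zeta\leq 2.
\end{equation}
We are now in the situation of Section 4, with $P_0=\{|s|<1+\eta\}$. The coordinate $v_1$ is obtained by integrating the density of $\Omega$ with respect to $|y|-R$.

Choose an open embedding
\[
g:\{|\xi|<3\}\times S^{k-2}\longrightarrow\{|x'|<5\rho\}
\]
such that the image of $\{|\xi|<1\}\times S^{k-2}$ contains $\{|x'|\leq 2\rho\}$. To obtain it, take a tubular neighborhood of a round sphere $S^{k-2}\subset\R^k$ through the origin and apply a radial diffeomorphism. Put $N=S^{k-2}\times S^{l-1}$, a closed manifold of dimension $n-3$, and let $X$ be given by (\ref{X}). From (\ref{domain}), (\ref{small}) and (\ref{positive}), it follows that $g$ identifies $X\times N$ with an open subset of $U-\{x=0\}$. Apply Proposition \ref{surgery} with $B'=w(C)$, and pull the deformation back to $X\times N$.

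For $0<\delta<\rho^2$, let
\[
S_0=\{x\ /\ |Q(x)|<\delta,\ x'\in g(\{|\xi|<\tfrac{11}{10}\}\times S^{k-2})\}.
\]
Its part with $|\xi|>1$ is the product $V_0\times N\times(-\delta,\delta)$, the last coordinate being $Q$. We glue $V\times N\times(-\delta,\delta)$ to $S_0$ along this part. We obtain a manifold $S$ to which $Q$ extends as a proper function $\widetilde Q$ with values in $(-\delta,\delta)$ and with no new critical points.

Take $A$ and $\delta$ so small that $(y,\tau)\in B''$ and $|\zeta|<1$ whenever $(y,z)\in A$ and $|\tau-u(y,z)|<\delta$. Define $\iota$ as the inclusion on $A\times S_0$, and by
\[
\iota(y,z,\xi,\vartheta,a)=(\Theta(\xi,\zeta,y,\tau),\vartheta),\qquad\tau=u(y,z)+a,
\]
on $A\times V\times N\times(-\delta,\delta)$. The two definitions agree on the overlap and each one is an open embedding. Moreover, the points of $A\times S_0$ with $|\xi|\leq 1$ do not belong to $X\times N$, since they have $|\zeta|<1$. Hence $\iota$ is injective, and the structure has not been changed near these points. At the other points $(ii)$ follows from $\Theta^*\mu_1=\Omega$. \hfill$\Box$

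\begin{proposition}\label{elimination}
Assume $(T_q)$. A formal structure with a wrinkle on $U$ is homotopic, with compact support in $U$, to one which is holonomic on $U$.
\end{proposition}
{\it Proof:} We apply Lemmas \ref{flux} and \ref{closing}, keeping the regularization equal to $dw$ outside a sufficiently small neighborhood of $D$. It remains to make the flow of $\mu_W$ transverse to the critical level $K=A\times\{0\}$.

First, we claim that there is a $(q-1)$-form $\alpha$ on $A$, with compact support, such that $\mu|_A+d\alpha>0$. Fix $s$ with $|s|\leq 1$. The form $\mu$ is positive on $A_s-D_s$, and so its integral over a connected relatively compact neighborhood of $C_s$ is positive. On this neighborhood there is a positive form which has the same integral and agrees with $\mu$ outside a compact set. The difference is $d\alpha_s$, for some $\alpha_s$ with compact support. The same form $\alpha_s$ works for the nearby parameters, and $0$ works for $|s|>1$. A partition of unity in $s$ proves the claim. We extend $\alpha$ to $W$ with compact support.

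Now, $\mu_W$ is a nowhere zero multiple of $dy'\wedge(u_z\,dz+da)$. Choose a function $\tilde u$ on $W$ which is positive on $K$ and equal to $u_z$ outside a compact set. Replacing $u_z$ by $(1-\sigma)u_z+\sigma\tilde u$ in the Jacobian matrix of $(y,u+a)$, we obtain epimorphisms $G_\sigma$ and nowhere zero forms $\omega_\sigma=G_\sigma^*\Omega$. Both $\omega_1$ and $\mu_W+d\alpha$ are positive on $K$, so that the segment between them is nowhere zero near $K$. Apply Lemma \ref{flow} to $\omega_\sigma$ followed by this segment, and reparametrize the square. We get a deformation $\mu_t$ of $\mu_W$ and nowhere zero forms $\omega_{t,\sigma}$, all equal to $\mu_W$ outside a compact set, with
\[
\omega_{t,0}=\mu_t,\qquad\omega_{0,\sigma}=\omega_\sigma,\qquad\omega_{1,\sigma}=\mu_1,\qquad\omega_{t,1}|_K>0.
\]

Let $\gamma_t$ be the cocycle of $\mu_t$. The map $G\mapsto G^*{\rm vol}$, from epimorphisms to nonzero $q$-forms, is a fibration. Therefore the square lifts to epimorphisms $G_{t,\sigma}:TW\to N(\gamma_t)$, equal to $d\gamma_t$ outside a compact set, with the values
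\[
G_{t,0}=d\gamma_t,\qquad G_{0,\sigma}=G_\sigma,\qquad G_{1,\sigma}=d\gamma_1
\]
prescribed on three sides. Let $\chi:S\to[0,1]$ be supported near $0$, with $\chi(0)=1$, and put $\pi={\rm id}\times\widetilde Q$. On $A\times S$ we consider the cocycles $\pi^*\gamma_t$ and the morphisms
\[
F_t=G_{t,\chi}\circ d\pi.
\]
Away from $A\times\{0\}$, $\pi$ is a submersion. Along $A\times\{0\}$, the image of $d\pi$ is $TK$, on which $G_{t,1}$ is an isomorphism. Hence $F_t$ is an epimorphism. Since $\pi$ is proper, $(\pi^*\gamma_t,F_t)$ is a homotopy with compact support. For $t=0$ it is the given cocycle with a regularization of $dw$, and for $t=1$ it is holonomic. \hfill$\Box$

In order to prove $(T_q)$ we need a variant which does not depend on it.

\begin{proposition}\label{variant}
Let $n=3$, $q\geq 3$ and $p=0$. Suppose that a formal structure on a connected oriented manifold is holonomic except for finitely many wrinkles, and that outside them there is a twisting path together with the ball of its standard torus. Then it is homotopic, with compact support, to a twisted basic volume.
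\end{proposition}
{\it Proof:} Denote by $\Sigma$ the union of the path and the ball. We will eliminate one wrinkle without changing the structure near $\Sigma$ or near the other discs $D$, and the result will follow by induction. Property $(T_q)$ is not used if $Q$ is definite, so we suppose that $(k,l)=(2,1)$. Then $N$ consists of four points and we need four handles.

Let $c_0\in C$ be the point with $z=0$ and $y=(1+\varepsilon,0,\dots,0)$. Since $C$ and the other discs have codimension 3, there is an arc from $c_0$ to $\Sigma$ which starts radially outwards in $y$ and otherwise avoids them. In the proof of Lemma \ref{closing}, take $A_0$, $\rho$, $\kappa$ and $\eta$ small, and consider the compact set
\[
Z=(\overline{A_0}\times\{|x|\leq 10\rho\})\cap\{|y|\leq R\}.
\]
It misses $\Sigma$ and meets the arc only in an initial segment. The four half-boxes $\cD\times(O\cap\{v_1>0\})$ lie in $\{|y|>R\}$, close to $c_0$. Thus they can be joined to the rest of the arc outside $Z$. Consequently, if we remove $Z$ and small closed neighborhoods of the other discs, the half-boxes lie in the component $X_+$ which contains $\Sigma$. This component is twisted.

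Lemma \ref{handle} provides four disjoint handles which avoid $\Sigma$. By Remark \ref{external}, we obtain an embedding $\Theta$ for each point of $N$. Their images are disjoint, and they miss the part $|\xi|\leq 1$ of $A\times S_0$, which is contained in $Z\cap\{|y|<R\}$. The rest of the proofs of Lemma \ref{closing} and Proposition \ref{elimination} does not change. \hfill$\Box$

\section{Deformation of a flow box to a twisted structure}

\subsection{Existence of a twisted structure}

\begin{proposition}\label{existence}
On $\R^3\times\R^4$ there is a twisted basic volume which is homotopic to $dv$, with compact support, through nowhere zero decomposable forms.
\end{proposition}
{\it Proof:} Let $O\subset\R^4$ be a thin neighborhood of an arc in $\{v_1\geq 0\}$ which joins two points of $\{v_1=0\}$. Consider the open set
\[
(\R^3\times\{v_1<0\})\ \cup\ \Big(\bigcup_{r\in J}H_r\times O\Big)\subset\R^3\times\R^4.
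\]
Cut it over a cross section of $O$ in $\{v_1>0\}$ and glue it back using $\varphi$ on each torus. We obtain a 7-manifold $Z$ with a submersion $g:Z\to\R^4$. The basic volume $g^*dv$ is twisted, as one sees by following the arc and returning through $\{v_1<0\}$.

The manifold $Z$ is the interior of a ball with $T^2\times D^1\times D^4$ attached, and so it has a handle decomposition with indices at most 3. The spin structure which $\R^3$ induces on $H_r$ corresponds to the quadratic form on $H_1(T^2,\mathbb{Z}_2)$ which vanishes on the longitude and on the meridian. Hence it is preserved by $\varphi$. It follows that the oriented bundle $\ker dg$ is spin. Since it has rank 3 and $Z$ has a 3-dimensional spine, it is trivial.

Complete a trivialization of $\ker dg$, by means of $dg$, to a trivialization of $TZ$. By Hirsch's theorem \cite{Hi}, any trivialization of the tangent bundle of an open manifold is homotopic to the differential of an immersion in the Euclidean space of the same dimension. A generic such immersion $Z\to\R^7$ embeds the spine. Shrinking $Z$ towards the spine, we obtain an embedding $Z\subset\R^3\times\R^4$ for which $dg$ is homotopic, through epimorphisms, to the differential of the projection $v$.

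Let $Z_1\subset Z$ be a compact neighborhood of the twisting path and of the ball of its standard torus. Choose $f:\R^7\to\R^4$ equal to $g$ near $Z_1$ and to $v$ outside a compact set. Cutting off the above homotopy, we get an epimorphism $F$ which is equal to $dg$ near $Z_1$ and is homotopic, with compact support, to the differential of $v$. Then $(f,F)$ is a formal structure with a single chart, holonomic near $Z_1$ and outside a compact set. Apply Theorem \ref{wrinkling} and Proposition \ref{variant}. The forms $F_t^*{\rm vol}$ give the required homotopy. \hfill$\Box$

\subsection{Tilting the leaves}

The homotopy of Proposition \ref{existence} does not consist of closed forms. We will turn it into a deformation by using four more transverse directions.

Let $Y$ be a manifold with a volume form $\nu_Y$. On $Y\times T^d$ we consider the volume $\nu=\nu_Y\wedge d\theta_1\wedge\dots\wedge d\theta_d$. Let $\Lambda$ be a 3-vector on $Y$ such that $i(\Lambda)\nu_Y$ is a basic volume, $\beta$ a closed $\R^d$-valued 1-form, and $f$, $g$ two functions which are constant on the leaves. The morphism
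\[
TY\longrightarrow TY\oplus\R^d,\qquad e\mapsto(fe,\,g\beta(e)),
\]
takes $\Lambda$ to a decomposable $T^d$-invariant 3-vector on $Y\times T^d$, which we denote by $\Lambda(f,g\beta)$.

\begin{lemma}\label{tilt}
The form $i(\Lambda(f,g\beta))\nu$ is closed. So is $i(\Xi)\nu$, for every $T^d$-invariant 3-vector $\Xi$ which is tangent to the tori $\{y\}\times T^d$.
\end{lemma}
{\it Proof:} The form $i(\Xi)\nu$ is a sum of terms $h(y)\,\nu_Y\wedge d\theta_I$, and these are closed. This proves the second assertion, and also the first one on the interior of $\{f=0\}$.

Near a point with $f\neq 0$, write $\beta=d\Phi$ and put $\Psi(y,\theta)=(y,\theta+g\Phi/f)$. The local diffeomorphism $\Psi$ preserves $\nu$. As $f$ and $g$ are constant on the leaves, we have
\[
\Lambda(f,g\beta)=\Psi_*(f^3\Lambda),\qquad d(i(f^3\Lambda)\nu)=0.
\]
The first assertion follows by continuity. \hfill$\Box$

\begin{theorem}\label{birth}
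Property $(T_q)$ holds for all $q\geq 8$.
\end{theorem}
{\it Proof:} Put $d=q-4\geq 4$ and $Y=T^3\times\R^4$, with coordinates $(x,v)$ and the standard volume. Let $\Lambda_0=\partial/\partial x_1\wedge\partial/\partial x_2\wedge\partial/\partial x_3$. Inserting Proposition \ref{existence} in a flow box, we obtain a twisted structure $\Lambda_1$ and a homotopy $\Lambda_t$ of nowhere zero decomposable 3-vectors, with compact support. Write $\Lambda_t=e_1^t\wedge e_2^t\wedge e_3^t$, where $e_i^t=\partial/\partial x_i$ for $t=0$ and outside a compact set.

Let $\beta_0=(dx_1,dx_2,dx_3,0,\dots,0)$. For maps $\Phi:Y\to\R^d$, consider the condition that $\beta_0+d\Phi$ be injective on the leaves of $\Lambda_1$. In a principal subspace it defines the empty set, the whole space, or the complement of a 2-plane in $\R^d$. Since $d\geq 4$, it is ample. It has a formal solution which sends $e_1^1,e_2^1,e_3^1$ to the first three vectors of the basis of $\R^d$ and agrees with $\beta_0$ outside a compact set. Theorem \ref{gromov} gives a solution $\beta_1=\beta_0+d\Phi$, with $\Phi$ of compact support, which is homotopic to this formal solution. Consequently, $\Lambda_0(0,\beta_0)$ and $\Lambda_1(0,\beta_1)$ are joined by a homotopy $\Xi_t$, with compact support, of nowhere zero decomposable invariant 3-vectors tangent to the tori $T^d$.

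Choose functions $\chi_1,\chi_2:\R^4\to[0,1]$ with compact support, such that $\chi_1=1$ near the projections of the supports of $\Lambda_1-\Lambda_0$, of $\Phi$ and of the homotopy $\Xi_t$, and $\chi_2=1$ on the support of $\chi_1$. T hey are constant on the leaves of $\Lambda_0$ and on those of $\Lambda_1$. For $i=0,1$, consider the path
\[
\Lambda_i(1,t\chi_2\beta_i)\quad\mbox{followed by}\quad\Lambda_i(1-t\chi_1,\chi_2\beta_i),\qquad 0\leq t\leq 1.
\]
These 3-vectors are nowhere zero. By Lemma \ref{tilt}, each path defines a deformation with compact support of the product structure $\Lambda_i$ on $Y\times T^d$. The end points of the two paths differ only on a compact subset of the interior of $\{\chi_1=1\}$, where they are $\Xi_0$ and $\Xi_1$.Thus we can follow the first path, then $\Xi_t$, and then the second path backwards. This is a deformation with compact support from the product structure $\Lambda_0$ to the product structure $\Lambda_1$, which is twisted. Its support lies in the interior of $T^3\times O\times T^d$, for some closed ball $O\subset\R^4$.

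It remains to place this deformation in $\R^3\times\R^q$. Embed $O\times T^d$ in the interior of the disc $D^q$, and extend its volume form to a volume form $\Omega$ on $D^q$. The tori $H_r\times\{v\}$ are the fibers of a tube over $W=J\times\R^q$. Take an embedded copy $K$ of $S^1\times D^q$ in $W$. Near $K$ the form $\Omega-dv$ is exact, and $\Omega$ and $dv$ are homotopic as nowhere zero forms. By Lemma \ref{flow}, we can deform $dv$ so that it becomes $\Omega$ on $K$. The lifted structure contains the product $T^3\times D^q$, foliated by the tori $T^3$ and with basic volume $\Omega$. We perform the previous deformation in this product. \hfill$\Box$

\section{The classification theorem}

\begin{theorem}\label{main}
Let $M$ be a closed oriented manifold of dimension $n+q$, with $n\geq 3$ and $q\geq 8$. Let $P$ be a compact manifold and $K\subseteq M\times P$ a closed set which contains $M\times\partial P$. Then every formal structure $(\gamma,F)$ on $M\times P$ which is holonomic near $K$ is homotopic, relative to a neighborhood of $K$, to a family of basic volumes of order $n$. The classes $[\mu_{\gamma_s}]\in H^q(M,\R)$ are constant during the homotopy.
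\end{theorem}
{\it Proof:} By Theorem \ref{wrinkling}, we may suppose that the structure is holonomic except for finitely many disjoint wrinkles, which do not meet $K$ and project into coordinate balls of $M$. By Theorem \ref{birth} and Proposition \ref{elimination}, each of them is eliminated by a homotopy with compact support in its domain. Such a homotopy changes $\mu_{\gamma_s}$ by closed $q$-forms with compact support in a ball of dimension $n+q>q$, and these forms are exact. \hfill$\Box$

In the following corollaries, $M$, $n$ and $q$ are as in Theorem \ref{main}.

\begin{corollary}\label{classification}
For every closed manifold $P$, the natural map from the deformation classes of families of basic volumes parametrized by $P$ to the homotopy classes of formal structures on $M\times P$ is a bijection.

In particular, two regular Nambu-Poisson structures of order $n$ with null modular class are joined by a smooth path of such structures, with a smooth path of invariant volumes, if and only if their formal structures are homotopic.
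\end{corollary}
{\it Proof:} For surjectivity, apply Theorem \ref{main} with $K=\emptyset$. For injectivity, make the given homotopy constant near its ends and apply the theorem with $P\times[0,1]$ as manifold of parameters. The last assertion follows from Section 2.1. \hfill$\Box$

Along such a path, the duality of \cite{ILLMP} between the Nambu-Poisson cohomology and the canonical homology holds at every time. Next, we give some statements in which no cocycle appears.

\begin{corollary}\label{submersions}
Let $\Omega$ be a volume form on a manifold $B$ of dimension $q$, and let $f_0,f_1:M\to B$ be two submersions. If $df_0$ and $df_1$ are homotopic through bundle epimorphisms $TM\to TB$, then there is a deformation of $f_0^*\Omega$ to $f_1^*\Omega$ with constant cohomology class.
\end{corollary}
{\it Proof:} If the epimorphisms $F_t$ cover the maps $f_t$, then the pullbacks by $f_t$ of the cocycle of $\Omega$, together with $F_t$, form a homotopy of formal structures. \hfill$\Box$

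No assumption is made on the topology of the fibers of $f_0$ and $f_1$.

\begin{corollary}\label{coframes}
Let $\alpha^1_s,\dots,\alpha^q_s$ be pointwise independent 1-forms on $M$ which depend on a point $s$ of a closed manifold. Then the family $\alpha_s^1\wedge\dots\wedge\alpha_s^q$ is homotopic, through families of nowhere zero decomposable forms, to a family of exact basic volumes.
\end{corollary}
{\it Proof:} Take the cocycle of a constant map $M\to\R^q$ and $F=(\alpha^1,\dots,\alpha^q)$. \hfill$\Box$

The next result shows that the topology of the leaves is far from being a deformation invariant.

\begin{corollary}\label{leaves}
Suppose in addition that $q>n$, and let $L$ be a closed connected parallelizable manifold of dimension $n$. Then every basic volume on $M$ has a deformation, with compact support in any given flow box, to one which has an open set of leaves diffeomorphic to $L$. For $n=3$, one can take as $L$ any closed connected oriented 3-manifold.
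\end{corollary}
{\it Proof:} By Hirsch's theorem and general position, $L\times\R^q$ embeds in the flow box in such a way that the differential of the second projection is homotopic, through epimorphisms, to the differential of $v$. Proceeding as in the proof of Proposition \ref{existence}, we obtain a homotopy of formal structures, with compact support in the box, which ends in the product structure near $L\times D^q$. Apply Theorem \ref{main}, relative to $L\times D^q$ and to the complement of the box, to make this end point holonomic. Then apply it again to the resulting path, relative to its ends and to the complement of the box. \hfill$\Box$

\begin{remark}{\rm
$(i)$ Theorem \ref{main} is false for $q=1$. Every odd-dimensional sphere has a formal structure, while a closed manifold with a nowhere zero closed 1-form fibers over the circle \cite{Ti}.

$(ii)$ It is also false for $n=2$. Let $M=\Sigma\times T^q$, where $\Sigma$ is a closed oriented surface of genus $g\geq 2$ and $q\geq 2$, and let $\gamma$ be the cocycle of the second projection. There is an epimorphism $F$ whose kernel is the pullback of the oriented plane bundle over $\Sigma$ with Euler number $2g-2$, since this bundle is stably trivial. A basic volume in the same homotopy and cohomology classes would define an invariant transverse measure with positive average Euler characteristic. By a theorem of Connes \cite{Co} (see also \cite{Ca}), some leaf would be a sphere. The Euler class would not vanish on this sphere, which contradicts $\pi_2(M)=0$.

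$(iii)$ For $q\geq 3$, the proof shows that Theorem \ref{main} holds in codimension $q$, for all the orders $n\geq 3$, as soon as the single local statement $(T_q)$ is true. We do not know whether $(T_q)$ holds for $q\leq 7$.}
\end{remark}

\end{document}
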